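\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\G{\Gamma}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\PP{\mathfrak{P}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\bq{\begin{quote}}
\def\eq{\end{quote}}
\def\pf{\noindent{\em Proof.} }
\def\qed{\hfill$\Box$\medskip}
\newtheorem{obs}{Observation}
\newtheorem{lem}{Lemma}

\title{Remark on the termination of non-abelian descent for twists of hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

In \cite{kim}, Kim described a non-abelian descent for finding the rational points of a proper hyperbolic curve $X/\Q$ with a rational base point. Write $\G=\Gal(\bar\Q/\Q)$ and let $J$ be the Jacobian of $X$. The descent {\em begins} once one has an $N$ for which $X(\Q)$ injects into $H^1(\G,J[N])$. It {\em terminates} when the classes that survive lifting to a large finite quotient of the fundamental group are exactly those of the rational points. Kim's two results are the implications
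\bq
Bloch--Kato conjecture and two computability hypotheses $\Rightarrow$ the descent begins,

section conjecture $\Rightarrow$ the descent terminates.
\eq
The purpose of this paper is to remove all of these hypotheses for almost every quadratic twist of every hyperelliptic curve. We do so by proving the section conjecture for these twists.

\medskip
\noindent{\bf Theorem.} {\em Let $f\in\Q[x]$ be any separable polynomial of degree at least $5$, and let $X_d$ be the smooth proper model of $dy^2=f(x)$. There is a $c=c(f)>0$ such that, for all but $O_f(D/(\log D)^c)$ of the squarefree integers $d$ with $|d|\le D$, every section of
$$\pi_1(X_d)\to\G$$
comes from a rational Weierstrass point. In particular, the section conjecture holds for these curves.}
\medskip

Nothing is assumed about the Galois group of $f$, or about the rank, the Shafarevich--Tate group or the modularity of the Jacobian. When $f$ has odd degree, every $X_d$ has a rational point, as in \cite{kim}. The descent then begins with $N=2$ and terminates, for almost all $d$ (Observation 3).

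The algorithmic side of Kim's problem has moved a long way since 2007. Alp\"oge \cite{alpoge} used modularity to treat curves mapping to Hilbert modular varieties. Alp\"oge and Lawrence \cite{AL} gave an algorithm for all curves under the Hodge, Tate and Fontaine--Mazur conjectures. An unconditional height bound has recently been announced by Alp\"oge and an anonymous collaborator (see the account in \cite{asiryan}). We do not use it. A height bound finds the points, but it says nothing about sections that do not come from points, and these are what could prevent the descent from terminating. The same applies to Granville's deduction from the $abc$ conjecture that few twists have non-trivial points \cite{granville}.

On the side of sections, the $p$-adic section conjecture has been proved in \cite{openai}. Together with the work of Stoll \cite{stoll}, it gives the global conjecture when the Jacobian has a non-zero quotient with finite Mordell--Weil and Shafarevich--Tate groups, as happens for $X_0(N)$ and $X_1(N)$. Fermat curves are treated in \cite{fermat}. For arbitrary curves over $\Q$, Betts and Stix \cite{BS} showed that the sections have only finitely many localizations at each prime. As far as we know, the section conjecture has been established for proper curves over $\Q$ {\em with} rational points only when the curves are geometrically special. The theorem applies to twists of any curve $y^2=f(x)$, and so of any curve of genus two over $\Q$.

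The proof has three parts. Character sums show that a section of a typical $X_d$ induces a section of a genus one curve that does not depend on $d$. The oscillation of residue symbols is used here as in \cite{HB}, \cite{FIMR} and \cite{smith}. Next we exhibit genus two curves on which the section of one Weierstrass point is isolated. This uses Kodaira's families and Faltings' lemma, in the way that Betts and Stix adapted from \cite{LV}. Toric ranks serve to distinguish the factors of a fibre, a device that also appears in \cite{porowski}. Finally, we pass from the genus one curve to such a genus two curve by means of torsion points, a construction suggested by \cite{BT}.

We do not prove the section conjecture for every twist, or for non-hyperelliptic curves, and the exceptional set of $d$ is not made explicit.

\section{A short review}
Curves are smooth, proper and geometrically connected. Let $Y$ be a curve of positive genus over a number field $K$. Sections of $\pi_1(Y)\to G_K$ are taken up to conjugation by the geometric fundamental group. A section $s$ is {\em Selmer} if at every place $v$ it comes from a point $P_v\in Y(K_v)$. At finite places this {\em local point} is unique. We quote two results for curves of genus at least two.
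\begin{itemize}
\item[(A)] Over a finite extension of $\Q_p$, every section comes from a rational point \cite{openai}. As the same is known over $\mathbb R$, every section over $K$ is Selmer.
\item[(B)] A Selmer section whose local points all lie on one finite subscheme of $Y$ comes from a point of $Y(K)$ (\cite{stix}, Corollary 5, after \cite{stoll}).
\end{itemize}
We shall prove the theorem for Selmer sections. The passage to all sections is our only use of (A).

Selmer sections can be restricted to finite extensions and pushed forward along morphisms. If $Y'\to Y$ is a torsor under a finite commutative group scheme $G$, then $s$ determines a class in $H^1(K,G)$, which localizes to the class of the fibre over $P_v$. When this class vanishes, $s$ lifts to a Selmer section of a component of $Y'$, with local points above the $P_v$. We need two instances.

A function $h$ whose divisor is divisible by $2$ gives a class $h(s)\in K^*/K^{*2}$, which localizes to $h(P_v)$. If $P_v$ is a zero or pole of $h$, it is to be replaced here by a nearby point.

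An Albanese map $Y\to J$ gives a class $\alpha(s)\in H^1(K,TJ)$, where $TJ$ is the full Tate module. This class lies in the profinite group $\varprojlim_N\mathrm{Sel}_N(J)$.

A {\em Chebotarev set} is a set of primes defined, up to finitely many exceptions, by a condition on Frobenius in a finite Galois extension. The first lemma is a form of results in \cite{stoll}, section 3.

\begin{lem}\label{cheb}
Let $A/K$ be an abelian variety and let $\alpha_1,\dots,\alpha_r\in H^1(K,TA)$ be non-zero. There are an integer $N$ and a Chebotarev set of primes $\p$, of positive density, such that every $\alpha_i$ is non-zero in $H^1(K_\p,A[N])$.
\end{lem}

\pf The torsion in $H^1(K,T_\ell A)$ is $A(K)[\ell^\infty]$. Hence there is a finite set $\Lambda$ of primes such that each $\alpha_i$ either is the class of a torsion point whose order involves only primes in $\Lambda$, or has a non-torsion component at some $\ell\in\Lambda$. Project all classes to $T=\prod_{\ell\in\Lambda}T_\ell A$, and let $H\subset G_K$ be the kernel of the action on $T$.

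By \cite{bogomolov}, the group $G_K/H$ has a central element acting on $T_\ell A$ as a homothety different from $1$. So $H^1(G_K/H,T_\ell A)$ is torsion. The non-torsion $\alpha_i$ therefore restrict to homomorphisms $H\to T$ with infinite image, while the torsion ones restrict to zero. Choose $N_1$ so that each of the infinite images has more than $r$ elements modulo $N_1$.

Let $g$ be a Frobenius element at a large prime, acting trivially on $T/N_1T$. Then $(g-1)T$ is open in $N_1T$. For the torsion classes we have $\alpha_i(g)\notin(g-1)T$, since torsion injects under reduction. For each of the other classes, the $h\in H$ with $\alpha_i(h)+\alpha_i(g)\in N_1T$ have measure less than $1/r$. So for some $h\in H$ we have $\alpha_i(hg)\notin(hg-1)T$ for all $i$. This is visible modulo some $N$, and Chebotarev's theorem applies. \qed

\begin{lem}\label{support}
Let $Y$ have genus at least two and let $W\subset Y(\bar K)$ be finite. If the local points of a Selmer section $s$ reduce into $W$ at a set of primes of density one, then $s$ comes from $Y(K)$.
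\end{lem}

\pf Extend $K$ so that the points of $W$ are rational. Lemma \ref{cheb}, applied to the classes $\alpha(s)-z$ with $z\in W$, shows that $\alpha(s)=z$ for some $z$. Since $J(K_v)$ injects into $H^1(K_v,TJ)$, every local point equals $z$. Now apply (B) over the original field. \qed

Throughout, $d$ is squarefree and $|d|\le D$. {\em Almost all} $d$ means all but $O(D/(\log D)^c)$, for some $c>0$. For a bounded function $w\ge0$ on the primes, we have by \cite{HR}
\begin{equation}\label{mean}
\sum_{m\le x\ \mathrm{squarefree}}\ \prod_{p\mid m}w(p)\ll\frac{x}{\log x}\exp\Big(\sum_{p\le x}\frac{w(p)}p\Big).
\end{equation}
The implied constant depends only on the bound for $w$. In particular, almost all $d$ have a prime factor in any given Chebotarev set of positive density.

\section{Starting the descent}
Let $F/\Q$ be a finite Galois extension. Let $S$ be a finite set of primes containing $2$ and the primes ramified in $F$, and so large that the primes above $S$ generate the class group of every subfield of $F$. For $K\subset F$, write $K(S,2)$ for the finite group of classes in $K^*/K^{*2}$ with even valuation outside $S$.

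For each $K'\subset F$ and each prime $\q$ of $K'$ of degree one outside $S$, fix an integer $\pi_\q$ of $K'$ that generates $\q$ away from $S$ and has all its conjugates $O((N\q)^{1/[K':\Q]})$. For a set $I$ of embeddings $K'\to F$, put
$$N_I(\pi)=\prod_{\gamma\in I}\gamma(\pi).$$
Because $\q$ has degree one, each prime of $F$ above $N\q$ divides exactly one of the $\gamma(\pi_\q)$, and divides it once.

Put $L=(\log D)^A$, where the constant $A$ is large enough for the finitely many estimates in which it occurs. A prime outside $S$ is {\em large} if it exceeds $L$, and {\em small} otherwise.

\begin{lem}\label{osc}
Let $K,K'\subset F$, and let $I$ be a non-empty set of embeddings $K'\to F$ that is stable under $\Gal(F/K)$. There is an $\eta>0$, independent of $A$, such that for $Z\le D$ and $|a_\p|,|b_\q|\le1$,
$$\sum a_\p b_\q\Big(\frac{N_I(\pi_\q)}{\p}\Big)\ll ZL^{-\eta}(\log D)^3.$$
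The sum is over primes $\p$ of $K$ and $\q$ of $K'$ whose norms are distinct large primes $p,q$ with $pq\le Z$.
\end{lem}

\pf By dyadic decomposition and Perron's formula, it suffices to bound the sum $B$ over $p\le P$, $q\le Q$ by $O(PQ\min(P,Q)^{-\eta})$. The terms with $p=q$ may be included. Write $[w,\mathfrak a]$ for the Jacobi symbol $(N_I(w)/\mathfrak a)$, which is multiplicative in each variable.

Suppose $P\le Q$, and put $r=3[K':\Q]$. H\"older's inequality gives
$$|B|^r\ll P^{r-1}\sum_w\Big|\sum_\p a'_\p[w,\p]\Big|,\qquad |a'_\p|\le1.$$
Here $w$ runs over the integers of $K'$ in a cube of side $\asymp Q^3$ containing all products of $r$ of the $\pi_\q$. Each Frobenius orbit in $I$ contributes to $[w,\p]$ the quadratic symbol of $w$ at a different prime of $K'$ above $p$. So for $p\ne p'$ the character $w\mapsto[w,\p\p']$ is non-principal modulo $pp'$, and its sum over the cube is $O(P^2Q^{r-3})=O(Q^r/P)$. By Cauchy's inequality the displayed sum over $w$ is $O(P^{1/2}Q^r)$. Hence $B\ll PQ\cdot P^{-1/(2r)}$.

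If $Q\le P$, exchange the roles of the two variables. For $q\neq q'$, the character $\mathfrak a\mapsto[\pi_\q\pi_{\q'},\mathfrak a]$ is a ray class character of $K$ that is ramified above $q$ and has a modulus of norm $Q^{O(1)}$. By Landau's form of the P\'olya--Vinogradov inequality, its sum over the ideals of norm at most $P^r$ is $O(P^r/Q)$, once $r$ is a large enough constant. The same argument gives $B\ll PQ\cdot Q^{-1/(2r)}$. \qed

We use this estimate twice, and it is convenient to isolate the counting argument. Suppose that each prime $p\notin S$ has a finite set of {\em labels}, and that each label $\lambda$ has a finite abelian group $\cI_\lambda$ of {\em tests}, all of bounded size. Suppose that a character $I\mapsto[\mu,I]\in\{\pm1\}$ of $\cI_\lambda$ is given for every label $\mu$ at another prime, and also for $\mu=\lambda$. A {\em labelling} of $d$ is a choice of a label $\lambda_q$ for each $q\mid d$ outside $S$. It {\em passes} if
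$$\prod_q[\lambda_q,I]=1\quad\mbox{for all large $p\mid d$ and all $I\in\cI_{\lambda_p}$.}$$

\begin{lem}\label{sift}
Let $\cR_1,\dots,\cR_t$ be disjoint sets of labels, and let $\cO_1,\dots,\cO_t$ be disjoint sets of tests. Assume that for each $j$ the sums $\sum a_Ib_\mu[\mu,I]$, over $I\in\cO_j$ and $\mu\in\cR_j$ at distinct large primes with product at most $Z$, satisfy the bound of Lemma \ref{osc}. Let $w(p)$ be the sum, over the labels $\lambda$ at $p$, of the proportion of $\cI_\lambda$ lying outside $\bigcup\cO_j$. Assume that
$$\sum_{L<p\le D}w(p)/p\le(1-\delta)\log\log D+O(1)$$
for some $\delta>0$. Then for almost all $d$ there is no passing labelling in which every $\cR_j$ occurs at a large prime.
\end{lem}

\pf We count labelled integers $d$ together with large primes $q_1,\dots,q_t$ dividing $d$ such that $\lambda_{q_j}\in\cR_j$. Drop the tests at the $q_j$. Detect the tests at each other large $p\mid d$ by the factor
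$$\frac1{|\cI_{\lambda_p}|}\sum_{I_p\in\cI_{\lambda_p}}\ \prod_q[\lambda_q,I_p],$$
and expand the product of these factors.

Consider first the terms with no $I_p$ in $\bigcup\cO_j$. At small primes, redefine $w(p)$ to be the number of labels. For any $\epsilon>0$ these terms contribute
$$\ll_\epsilon\sum_d\prod_{p\mid d,\ p\notin S}(w(p)+t\epsilon).$$
For small $\epsilon$ this is $O(D/(\log D)^{\delta/2})$ by (\ref{mean}), since the small primes contribute only a power of $\log L$.

Distribute each remaining term equally among the primes $p$ for which $I_p$ lies in some $\cO_j$. For such a $p$, fix $m=d/(pq_j)$ together with all the choices made at the primes of $m$. What is left has the form $\sum a_Ib_\mu[\mu,I]$, with $pq_j\le D/|m|$. No second symbol links $p$ to $q_j$, because the tests at $q_j$ were dropped. There are boundedly many choices at each prime of $m$. Summing over $m$ therefore gives $O(DL^{-\eta}(\log D)^{O(1)})$, which is acceptable for large $A$. \qed

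\begin{lem}\label{unram}
Put $n=[F:\Q]$, and let $\cQ$ be a Chebotarev set of density at most $\epsilon=2^{-n-2}/n$. The following holds for almost all $d$. Let $\beta\in F^*/F^{*2}$, and suppose that
\begin{itemize}
\item[(i)] outside $S$, the class $\beta$ has odd valuation only above prime factors of $d$ that are small or belong to $\cQ$;
\item[(ii)] $\beta$ is a square in $F_\p$ whenever $\p$ lies above a large prime factor of $d$ outside $\cQ$.
\end{itemize}
Then $\beta\in F(S,2)$.
\end{lem}

\pf For each $q\notin S$, choose a prime of $F$ above $q$, and let $\q$ be the prime below it in its decomposition field. Away from $S$, every squarefree ideal of $F$ dividing $q$ is generated by $N_I(\pi_\q)$ for a unique set $I$ of embeddings. Take these sets as the labels at $q$, allowing only the empty set when $q$ is large and outside $\cQ$. Then $\beta=u\prod_{q\mid d}N_{I_q}(\pi_\q)$ for some labelling and some $u\in F(S,2)$. We may fix $u$.

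At a large prime $p\notin\cQ$ that splits completely in $F$, take a group of tests of order two. Its non-trivial element expresses $(\beta/\p)=1$ for one chosen $\p\mid p$, with the symbol $(u/\p)$ assigned to the label at $p$. At other primes take the trivial group. Let $\cR_1$ consist of the non-empty labels, and $\cO_1$ of the non-trivial tests. The mean value of $w$ is at most $1+2^n\epsilon-1/(2n)<1$. By Lemmas \ref{osc} and \ref{sift}, for almost all $d$ the class $\beta$ has even valuation above every large prime.

It remains to exclude odd valuations above small primes. Write $d=d_0d_1$, where $d_1$ is the product of the large prime factors. By Rankin's trick, $|d_0|\le\exp((\log\log D)^3)$ for almost all $d$. Given $d_0$, there are $O(2^{n\omega(d_0)})$ candidates $\beta\ne1$, where $\omega$ counts prime factors. Let $\chi$ be the quadratic character of such a $\beta$, and $\mathfrak f$ its conductor. The standard bound $L(\sigma,\chi)\ll(\log 3N\mathfrak f)^n$ for $\sigma\ge1$ gives
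$$\sum_{N\p\le D}\chi(\p)/N\p\le O(\log\log\log D).$$
So the large split primes $p\le D/|d_0|$ outside $\cQ$ with $\chi(\p)=-1$ for some $\p\mid p$ have sum of reciprocals at least $(\log\log D)/(4n)$. By (ii), none of them divides $d_1$. By (\ref{mean}), this leaves $O(D|d_0|^{-1}(\log D)^{-1/(4n)})$ values of $d_1$. The sum over $d_0$ and $\beta$ costs only a power of $\log L$. \qed

We return to $X_d$. After a change of coordinates, $f$ has even degree $2g+2\ge6$. Let $\Omega$ be its set of roots. For $I\subset\Omega$ of even cardinality, the function
$$f_I=\prod_{e\in I}(x-e)$$
has even divisor on $X_d$.

\begin{obs}\label{begin}
There is a number field $F_0$, depending only on $f$ and containing $\Omega$, with the following property. For almost all $d$ and every Selmer section $s$ of $X_d$, there is a set $\Omega_0$ of four roots such that $f_{\Omega_0}(s)$ is a square in $F_0$.
\end{obs}

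\pf Let $F$ contain $\Omega$ and all $\sqrt{e-e'}$ for $e,e'\in\Omega$. Enlarge $S$ so that the roots are $S$-integers, and so that their differences and the leading coefficient of $f$ are $S$-units.

Let $x_p$ be the $x$-coordinate of the local point at $p\notin S$. If $p\mid d$, then $f(x_p)$ has odd valuation. So modulo each prime $\PP\mid p$ of $F$, the number $x_p$ is congruent to a unique root $c(\PP)$, which we call the {\em colour} of $\PP$. The equation of $X_d$ gives two facts.
\begin{itemize}
\item[(a)] $f_I(s)$ has odd valuation at $\PP$ exactly when $p\mid d$ and $c(\PP)\in I$.
\item[(b)] Suppose that $p\mid d$, that $c=c(\PP)\notin I$, and that $I$ is defined over $K\subset F$. Then $f_I(s)f_I(c)$ is a square in the completion of $K(c)$ at $\PP$.
\end{itemize}
Let $\Sigma\subset\Omega$ be the set of colours that occur above large primes. It is stable under $\G$. We claim that $|\Sigma|\le2$, for almost all $d$ and all $s$.

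Fix a $\G$-stable set $\Sigma$ with $|\Sigma|\ge3$, and let $\Sigma_1,\dots,\Sigma_t$ be its orbits. A label at $q$ is a root of $f$ modulo $q$. Equivalently, it is a prime $\q$ of degree one in the field defined by an irreducible factor of $f$. Let $\cR_j$ consist of the labels belonging to the factor with roots $\Sigma_j$, and allow only labels in $\bigcup\cR_j$ at large primes. We identify the embeddings of each of these fields with the roots of the factor. Then $N_I(\pi_\q)$ makes sense for every $I\subset\Omega$, and equals $1$ if $I$ contains no root of the factor.

The section $s$ gives a labelling of $d$. By (a), for every even set $I$ defined over $K\subset F$,
$$f_I(s)=u_K(I)\prod_{q\mid d,\ q\notin S}N_I(\pi_\q),\qquad u_K(I)\in K(S,2).$$
Each $u_K$ is a homomorphism for the operation of symmetric difference. There are finitely many systems $(u_K)$, so we may fix one.

For each large $p$, choose $\PP\mid p$. Let $\sigma$ be its Frobenius, $K=F^\sigma$, and $\p=\PP\cap K$. A label $\lambda$ at $p$ amounts to a root $c$ in the set $\Sigma^\sigma$ of fixed points. Let $\cI_\lambda$ be the group of $\sigma$-stable even subsets of $\Omega\setminus\{c\}$. Put $[\q,I]=(N_I(\pi_\q)/\p)$, with the additional factor $(u_K(I)f_I(c)/\p)$ when $\q=\lambda$. By (b), the labelling given by $s$ passes. Let $\cO_j$ consist of the tests for which $\Sigma_j$ is the first orbit that they meet. Lemma \ref{osc}, applied to the finitely many pairs $(K,I)$, gives the required bilinear bounds.

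To estimate $w(p)$, put $\phi=|\Sigma^\sigma|$. The proportion of tests in $\cI_\lambda$ that are disjoint from $\Sigma$ is $1/\nu$, where $\nu$ is the number of different sets $I\cap\Sigma$. There are two cases.

If $\sigma$ has a cycle of odd length outside $\Sigma^\sigma$, then every subset of $\Sigma^\sigma\setminus\{c\}$ can be completed to a test. So $\nu\ge2^{\phi-1}\ge\phi$.

Otherwise $\phi$ is even, and $\nu\ge2^{\phi-2}\ge\phi$ when $\phi\ge4$. When $\phi=2$, the set $\Sigma$ contains a further cycle, of even length, and so $\nu\ge2$.

Thus $w(p)\le1$ for every large $p$. If $\sigma=1$, we are either in the first case with $\phi\ge3$, or in the second with $\phi=|\Omega|\ge6$. Then $w(p)\le3/4$. Since the split primes have positive density, Lemma \ref{sift} proves the claim.

Now choose $\Omega_0$ disjoint from $\Sigma$. By (a), (b) and the choice of $F$, the class $f_{\Omega_0}(s)$ satisfies the hypotheses of Lemma \ref{unram}, with $\cQ$ empty. So it lies in $F(S,2)$, and we may take $F_0=F(\sqrt{F(S,2)})$. \qed

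\section{An isolated section}
Call distinct algebraic numbers $u_0,\dots,u_4$ a {\em chain} if there are places $v_1,v_2,v_3$ of $\bar\Q$, of odd residue characteristic, with the following property. All the $u_j$ are integral at $v_i$, and the only congruence between two of them modulo $v_i$ is $u_i\equiv u_{i+1}$. Given a chain in a number field $K$, consider the genus two curve
$$C:\ y^2=\prod_{j=0}^4(u-u_j)$$
with its Weierstrass point $\infty$.

\begin{lem}\label{family}
Over $\bar\Q$ there are a connected finite \'etale cover $\tilde C\to C$, a point $b$ above $\infty$, and a polarized abelian scheme $\cA\to\tilde C$ such that
\begin{itemize}
\item[(i)] the geometric generic fibre of $\cA$ contains no elliptic curve;
\item[(ii)] $\cA_b$ is isogenous to $E_1\times B$, where $E_1$ is an elliptic curve with multiplicative reduction at $v_1$, and $B$ has good reduction at $v_1$;
\item[(iii)] $\End(\cA_b)\otimes\Q$ is a product of copies of $\Q$.
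\end{itemize}
\end{lem}

\pf Put $r=1/(u-u_0)$, and write $1/(u_j-u_0)=t_j^2$ for $1\le j\le4$. Then $C$ has the equation $w^2=r\prod(r-t_j^2)$, and $\infty$ becomes the point $r=0$. So $C$ is the quotient of
$$Y:\ y^2=\prod_{j=1}^4(t^2-t_j^2)$$
by the free involution $(t,y)\mapsto(-t,-y)$. Define
$$E_1:\ y_1^2=t(t-t_2)(t^2-t_1^2),\qquad C_2:\ y_2^2=t(t+t_2)(t^2-t_3^2)(t^2-t_4^2).$$
Their normalized fibre product $V$ over the $t$-line is a double cover of $Y$. It is branched exactly at the two points with $t=0$, and its Prym variety is isogenous to $E_1\times J(C_2)$.

We move the branch points along the fibres of $Y\to C$, as in Kodaira's construction. These fibres define a map $C\to\mathrm{Pic}^2(Y)$. Pull back the squaring map $\mathrm{Pic}^1(Y)\to\mathrm{Pic}^2(Y)$, and take the component through the line bundle defining $V$. A further \'etale cover of even degree removes the obstruction in the Picard group of the base. We obtain $(\tilde C,b)$ and a smooth family of double covers of $Y$ with fibre $V$ at $b$. Let $\mathcal P$ be its Prym scheme.

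At $v_1$, the curve $E_1$ acquires a node and $C_2$ has good reduction. At $v_2$ and $v_3$, the Jacobian $J(C_2)$ has toric rank one and two respectively. If $J(C_2)$ is simple, its endomorphism algebra acts on a character group of rank one, so it is $\Q$. Otherwise its two elliptic factors are non-isogenous because of $v_2$, and have no complex multiplication because of $v_3$. Thus $\mathcal P_b$ satisfies (ii) and (iii).

Let $\mathcal P_0\subset\mathcal P$ be the abelian subscheme generated by the elliptic curves in the geometric generic fibre, and put $\cA=\mathcal P/\mathcal P_0$. Then (i) and (iii) hold. These elliptic curves have good reduction everywhere over a proper curve, so $\mathcal P_0$ is isotrivial. It remains to see that $E_1$ is not a factor of its fibre at $b$.

By Rauch's variational formula \cite{rauch}, the derivative of the period map of $\mathcal P$ at $b$ is the bilinear form
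$$(\omega,\omega')\mapsto c_1\omega(Q_1)\omega'(Q_1)+c_2\omega(Q_2)\omega'(Q_2).$$
Here $Q_1,Q_2\in V$ are the ramification points, and the differentials are evaluated in local coordinates. We have $c_1c_2\ne0$, because both branch points move with non-zero velocity. The forms $\omega_1=dt/y_1$ and $\omega_2=dt/y_2$ are non-zero at $Q_1$ and $Q_2$. The involution of $V$ over $E_1$ exchanges these points, fixes $\omega_1$ and negates $\omega_2$. So some combination $\omega'$ of $\omega_1$ and $\omega_2$ vanishes at exactly one of the two points, and the form is non-zero on $(\omega_1,\omega')$. Hence $\omega_1$ does not belong to an isotrivial factor. \qed

\begin{obs}\label{rigid}
Let $S$ be a finite set of primes of $K$ containing the bad primes of $C$. There is a finite set $\cT$ of primes outside $S$ such that every Selmer section of $C$ whose local points reduce to $\infty$ at $\cT$ is the section $s_\infty$ of $\infty$.
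\end{obs}

\pf Otherwise there are Selmer sections $s_i\ne s_\infty$ such that $s_i$ reduces to $\infty$ at the first $i$ primes outside $S$. We shall show that $s_i$ comes from $C(K)$ for infinitely many $i$. This is a contradiction, since $C(K)$ is finite \cite{faltings}.

By the theorems of Chevalley--Weil and Hermite, Selmer sections have finitely many classes modulo each characteristic open subgroup of the geometric fundamental group. After passing to a subsequence, the $s_i$ and their local points therefore converge. The limit is a Selmer section that reduces to $\infty$ at every prime outside $S$. By Lemma \ref{support} it is $s_\infty$.

Choose a finite extension $K'/K$ over which everything in Lemma \ref{family} is defined. We also require that the reduction types in (ii) are attained over $K'$, and that the $2$-adic algebraic monodromy group of $\cA_b$ is connected. For large $i$, the section $s_i$ lifts over $K'$ to a Selmer section of $\tilde C$, and these lifts can be chosen to converge to the section of $b$.

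For a Selmer section $s$ of $\tilde C$, let $T_\ell(s)$ be the pull-back of $T_\ell\cA$ along $s$, and put $V_\ell(s)=T_\ell(s)\otimes\Q$. At each place this is the Tate module of the fibre over the local point. So at the good primes of $\cA$ not dividing $\ell$ it is unramified, and its Frobenius traces are integers, independent of $\ell$, that satisfy the Weil bound. By Faltings' lemma (\cite{faltings}, proof of Satz 5), the semisimplification of $V_2(s)$ is determined by the traces at a fixed finite set of primes. Along our sequence these traces converge $2$-adically to those of $\cA_b$. Being bounded integers, they are eventually equal to them. Hence for large $i$ the lift $s$ has the same Frobenius polynomials as $\cA_b$ at all good primes. Fix such an $s$.

By (iii) and \cite{faltings}, the constituents of $V_\ell(s)$ are pairwise non-isomorphic, and each constituent $U$ satisfies $U\simeq U^*(1)$. An isotropic irreducible subrepresentation $U$ would occur a second time, as $V_\ell(s)/U^\perp$. So there is none, every subrepresentation has an orthogonal complement, and
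\begin{equation}\label{split}
V_\ell(s)\simeq V_\ell E_1\oplus V_\ell B\quad\mbox{for every $\ell$.}
\end{equation}
Let $e_\ell$ be the projector onto the first summand, and let $\ell^{c_\ell}$ be its denominator with respect to $T_\ell(s)$.

The resultant of the characteristic polynomials on $V_2E_1$ and $V_2B$ is a regular function on the connected monodromy group. It is non-zero at a Frobenius element at $v_1$, where the eigenvalues on the two summands have different absolute values. So the Frobenius polynomials of $E_1$ and $B$ are coprime for a set of good primes $\p$ of density one \cite{serre}.

Let $\p$ be such a prime, of residue characteristic $p$. Let $\bar A$ be the reduction of the fibre $\cA_{P_\p}$. The factorization of its Frobenius polynomial gives a central idempotent $e\in\End(\bar A)\otimes\Q$ whose image is an elliptic curve. On $T_\ell\bar A=T_\ell(s)$, for $\ell\ne p$, this idempotent acts as $e_\ell$. Already one prime $\p$ shows that $c_\ell=0$ for almost all $\ell$. Put $m=\prod\ell^{c_\ell}$, an integer that does not depend on $\p$.

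By Tate's theorem \cite{tate}, $p^{c_p}e_p$ is an endomorphism of the $p$-divisible group of $\cA_{P_\p}$ over the integers of $K'_\p$. By (\ref{split}), the two summands that it defines are isogenous to $E_1[p^\infty]$ and $B[p^\infty]$. On the special fibre, Frobenius therefore has the two coprime polynomials on these summands, so $e_p$ reduces to $e$. It follows that $me$ is integral at every prime, that is, $me\in\End(\bar A)$.

The endomorphism $\varphi=me$ is fixed by the Rosati involution and satisfies $\varphi^2=m\varphi$ and $\mathrm{Tr}\,\varphi^2=2m^2$. Endomorphisms with these properties have bounded Rosati norm. So they are represented by a scheme that is finite over a model of $\tilde C$ to which the polarized $\cA$ extends. By (i), its image misses the generic point. Hence there is a finite set $W\subset\tilde C(\bar\Q)$ such that $P_\p$ reduces into $W$ for a set of primes of density one. By Lemma \ref{support}, $s$ comes from a point. By (B), so does $s_i$. \qed

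\section{The descent and its termination}
One more consequence of Lemma \ref{cheb} is needed.

\begin{lem}\label{close}
Let $E/F$ be an elliptic curve, let $Z\subset E(F)$ be finite, and let $N\ge1$. The following holds for almost all $d$. If the local points of a Selmer section $s$ of $E$ reduce into $Z$ at all primes dividing $d$ outside $S$, then $\alpha(s)$ agrees with a point of $Z$ in $H^1(F,E[N])$.
\end{lem}

\pf The classes in $\varprojlim\mathrm{Sel}_M(E)$ that agree with no point of $Z$ modulo $N$ form a compact set. For each such class $\alpha$, apply Lemma \ref{cheb} to the $\alpha-z$, $z\in Z$. This gives an open neighbourhood of $\alpha$ and a Chebotarev set of positive density, at whose primes no section with class in that neighbourhood reduces into $Z$. Finitely many of the neighbourhoods cover the compact set. Almost all $d$ are divisible by a prime outside $S$ from each of the corresponding Chebotarev sets. \qed

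\noindent{\em Proof of the theorem.} By (A) we may assume that the section $s$ is Selmer. By Observation \ref{begin} we may fix $\Omega_0$ and assume that $f_{\Omega_0}(s)$ is a square in $F_0$. Let $E$ be the genus one curve $w^2=f_{\Omega_0}(x)$, and let $Z\subset E$ be the set of points above $\Omega\setminus\Omega_0$. Enlarge $F_0$ so that they are rational.

Over $F_0$, the section lifts to the \'etale double cover $X'$ of $X_d$ obtained by adjoining $w$. The map $X'\to E$ has degree two and is branched exactly over $Z$. At every prime dividing $d$, outside a fixed finite set, $x_p$ reduces to a root. This root is not in $\Omega_0$, since $f_{\Omega_0}(x_p)$ has even valuation. So the local point on $E$ reduces into $Z$.

We now make some choices, none of which depends on $d$ or $s$.

For $R\in Z$, take $R$ as the origin of $E$ and choose an equation $v^2=u^3+a_4u+a_6$. Choose places $v_1,v_2,v_3$ of good reduction for this equation, with distinct residue characteristics $p_1,p_2,p_3\ge5$. Let $K_i$ be a point of order $p_i$ in the kernel of reduction at $v_i$. Let $U_0$ have order $4$, let $U_1$ have order $3$, and put $U_{i+1}=U_i+K_i$ for $i=1,2,3$. Torsion of order prime to $p_i$ injects under reduction at $v_i$. It follows that the numbers $u_j=u(U_j)$ form a chain. Put
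$$h_R=\prod_{j=0}^4(u-u_j),\qquad C_R:\ y^2=h_R.$$
Let $n$ be an integer that kills all the $U_j$, for all $R$, and put $Z_R=[n]^{-1}Z$. This set contains the zeros $\pm U_j$ of $h_R$ and its pole, the origin.

Let $F\supset F_0$ be a Galois number field over which all points of the sets $Z_R$ are rational, and in which all finite values $h_R(z)$, $z\in Z_R$, are squares. Choose $S$ for $F$ as in section 2, containing the primes excluded so far and those dividing $n$. We also require that outside $S$ all our equations and maps have good reduction, and that the points of each $Z_R$ remain distinct. Put $F'=F(\sqrt{F(S,2)})$. Let $\cT_R$ be the set given by Observation \ref{rigid} for $C_R$ over $F'$.

Let $\cQ_t$ be the set of primes $p\notin S$ such that
$$\ell^t\ \Big|\ \prod_{\p\mid p}\#E(\F_\p)=\det(1-\mathrm{Frob}_p\mid T_\ell\,\mathrm{Res}_{F/\Q}E)$$
for some $\ell\mid n$. This is a Chebotarev set. On the $\ell$-adic Galois image, the function $\det(1-g)$ is analytic and is non-zero on the dense set of Frobenius elements. Its zero set therefore has measure zero, and the density of $\cQ_t$ tends to zero with growing $t$. Fix $t$ so that Lemma \ref{unram} applies to $\cQ=\cQ_t$. Finally, let $M$ be a common multiple of $n^t$ and of the numbers $\#E(\F_\p)$ for $\p\in\bigcup\cT_R$.

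By Lemma \ref{close}, for almost all $d$ the class of our section in $H^1(F,E[nM])$ is that of some $R\in Z$. Take this $R$ as the origin. Then the section lifts along $[nM]$. Pushing forward by $[M]$, we get a Selmer section $s''$ of
$$X''=X'\times_{E,[n]}E$$
whose local points $P_\p$ on the second factor lie in $M\cdot E(F_\p)$. The projection $X''\to E$ to that factor is ramified with index two over $Z_R$. So $h_R$ has even divisor on $X''$, and we obtain a class
$$\beta=h_R(s'')\in F^*/F^{*2}.$$
We check the hypotheses of Lemma \ref{unram}. Let $\p$ lie above $p\notin S$.

The valuation of $h_R(P_\p)$ is even unless $P_\p$ reduces to some $\pm U_j$. In that case it equals the valuation of $x_p-x(R)$, because $[n]$ is \'etale and $x-x(R)$ is a parameter at $R$. It then has the parity of the valuation of $d$. So $\beta$ has even valuation when $p\nmid d$.

Suppose that $p\mid d$ and $p\notin\cQ$. Then $P_\p$ reduces to a point $z\in Z_R$. If $z=\pm U_j$, then a non-zero $n$-torsion point of $E(\F_\p)$ is divisible by $n^t$, which forces $p\in\cQ$. If $z$ is the origin, then $u(P_\p)$ has negative valuation, and the Weierstrass equation shows that $u(P_\p)$ and $h_R(P_\p)$ are squares. For any other $z$, the value $h_R(P_\p)$ is congruent to the square unit $h_R(z)$. So $\beta$ is a square in $F_\p$.

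By Lemma \ref{unram}, for almost all $d$ we have $\beta\in F(S,2)$. Over $F'$, the section $s''$ therefore lifts to the cover obtained by adjoining $\sqrt{h_R}$, and so it induces a Selmer section of $C_R$. At the primes of $\cT_R$, the point $P_\p$ reduces to the origin, by the choice of $M$. So the section of $C_R$ reduces to $\infty$ at $\cT_R$. By Observation \ref{rigid} it is the section of $\infty$.

Consequently $P_\p$ is the origin for every $\p$, and all the local points of $s$ have $x$-coordinate $x(R)\in\Omega$. By (B), $s$ comes from a rational Weierstrass point. Since distinct rational points have distinct sections, the section conjecture holds for $X_d$. \qed

To finish, suppose that the curves $X=X_d$ have a rational Weierstrass point, and take it as base point. As in \cite{kim}, let $\Delta(i)$ be the quotient of the geometric fundamental group by the intersection of its open subgroups of index at most $i$, and let $\G_i=\pi_1(\mathrm{Spec}\,\Z[1/i!])$. Fix $i_0\geq 2$ larger than the bad primes of $X$. Let
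$$H_m\subset H^1(\G,J[2])$$
consist of the classes that lift to a system of classes in $H^1(\G_i,\Delta(i))$, $i_0\le i\le m$. We require the members of the system to be compatible after inflation to $\G$. The $H_m$ form a decreasing sequence of finite sets containing the image of $X(\Q)$.

\begin{obs}
For almost all $d$, the map $X_d(\Q)\to H^1(\G,J[2])$ is injective, and its image equals $H_m$ for all sufficiently large $m$. Thus the descent begins with $N=2$ and terminates.
\end{obs}

\pf By the theorem, all rational points are Weierstrass points. Almost all $d$ have a prime factor outside the set $S$ in the proof of Observation \ref{begin}. At such a prime, (a) shows that the classes $f_I(s)$ distinguish the Weierstrass points. These classes depend only on the image of $s$ in $H^1(\G,J[2])$, which proves the injectivity.

The sets $H^1(\G_i,\Delta(i))$ are finite. So by K\"onig's lemma, a class that lies in every $H_m$ lifts to a section. By the theorem it is the class of a rational point. \qed

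\begin{thebibliography}{99}
\bibitem{alpoge} L. Alp\"oge, Modularity and effective Mordell I. arXiv:2109.07917.
\bibitem{AL} L. Alp\"oge and B. Lawrence, Conditional algorithmic Mordell. arXiv:2408.11653.
\bibitem{asiryan} V. Asiryan, An explicit conditional height bound for perfect cuboids. arXiv:2612.17510.
\bibitem{BS} L. A. Betts and J. Stix, Galois sections and $p$-adic period mappings. arXiv:2204.13674.
\bibitem{bogomolov} F. Bogomolov, Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques. C. R. Acad. Sci. Paris 290 (1980).
\bibitem{BT} F. Bogomolov and Yu. Tschinkel, Unramified correspondences. Contemp. Math. 300 (2002).
\bibitem{faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. Invent. Math. 73 (1983).
\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, The spin of prime ideals. Invent. Math. 193 (2013).
\bibitem{granville} A. Granville, Rational and integral points on quadratic twists of a given hyperelliptic curve. Int. Math. Res. Not. (2007).
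\bibitem{HR} H. Halberstam and H.-E. Richert, On a result of R. R. Hall. J. Number Theory 11 (1979).
\bibitem{HB} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem. Invent. Math. 111 (1993).
\bibitem{kim} M. Kim, Remark on fundamental groups and effective Diophantine methods for hyperbolic curves. arXiv preprint, August 2007.
\bibitem{LV} B. Lawrence and A. Venkatesh, Diophantine problems and $p$-adic period mappings. Invent. Math. 221 (2020).
\bibitem{openai} OpenAI, The $p$-adic section conjecture. Preprint, September 2026, github.com/openai/math.
\bibitem{porowski} W. Porowski, Families of curves separating points. arXiv:2607.27746.
\bibitem{rauch} H. E. Rauch, Weierstrass points, branch points, and moduli of Riemann surfaces. Comm. Pure Appl. Math. 12 (1959).
\bibitem{serre} J.-P. Serre, Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. Publ. Math. IH\'ES 54 (1981).
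\bibitem{smith} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II. arXiv preprints, 2022.
\bibitem{stix} J. Stix, On the birational section conjecture with local conditions. Invent. Math. 199 (2015); arXiv:1203.3236.
\bibitem{stoll} M. Stoll, Finite descent obstructions and rational points on curves. Algebra Number Theory 1 (2007).
\bibitem{tate} J. Tate, $p$-divisible groups. Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.
\bibitem{fermat} The section conjecture for projective Fermat curves over the rational numbers. arXiv:2612.37200.
\end{thebibliography}
\end{document}
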